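# Positive Drift for the Thermostatted Lorentz Gas up to the Threshold of Hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study a particle which moves among discs of radius at most $r$ in the plane, under a constant field $E$ and a Gaussian thermostat. We prove that if $0<r|E|<1$, then almost every trajectory drifts in the direction of $E$ with positive speed. The discs need only be uniformly separated and block all long segments parallel to $E$. No periodicity or stationarity is assumed. In the periodic case there are finitely many Sinai-Ruelle-Bowen measures, and each has strictly positive entropy production. Earlier results of this kind required a periodic array and a sufficiently weak field. The constant $1$ cannot be increased.

## 1 The Weak Field Theorem and SRB Measures

Consider a point particle reflected elastically by fixed scatterers in the plane. It is driven by a field $E=(\varepsilon,0)$, $\varepsilon>0$, and a Gaussian thermostat keeps its speed equal to 1. Between collisions its position $q=x+iy$ and direction $\theta$ satisfy

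$$\dot q=e^{i\theta},\qquad \dot\theta=-\varepsilon\sin\theta. \tag{1}$$

This model is due to Moran and Hoover [12]. The basic rigorous result about it was obtained by Chernov, Eyink, Lebowitz and Sinai [6].

**Weak Field Theorem.** *Suppose the scatterers are smooth, strictly convex and periodic, and have finite horizon. If $|E|$ is sufficiently small, then absolutely continuous distributions converge to a unique stationary ergodic measure. Its current $\mathbf j$ satisfies $\mathbf j=\sigma E+o(|E|)$ with a positive definite matrix $\sigma$.*

An ergodic invariant probability measure is called an *SRB measure* here if its *basin*, the set of points whose empirical measures converge to it, has positive Lebesgue measure. Its *current* $\mathbf j$ is the mean velocity. Its *entropy production* is $\langle E,\mathbf j\rangle$, the mean rate at which (1) contracts phase volume. Nonnegativity of entropy production is a general fact [14]. Strict positivity means that the gas conducts. In [6] it follows from the expansion at $E=0$.

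The extensions in [4] and [5] also concern weak fields and periodic arrays. See [2] for numerical work at larger fields, and [3] for a recent account. Wojtkowski [17], [18] found a conformal change of variables which shows that, for discs of radius $r$, the system is uniformly hyperbolic whenever $r|E|<1$. It turns the system into an ordinary billiard, but one with infinite invariant measure and with scatterers of unbounded size. So it does not decide whether the particle is transported. We prove that it is, in the whole hyperbolic range and for arbitrary configurations.

## 2 Geometric and hyperbolicity conditions

Fix positive numbers $\varepsilon,\delta,r,L$. A *configuration* $\omega$ is a collection of closed discs $D$ with centers $q_D=(x_D,y_D)$ and radii $r_D$. We assume the *geometric conditions*

G1. $\delta\le r_D\le r$, and distinct discs are at distance at least $\delta$.

G2. Every horizontal segment of length $L$ contains the center of a ball of radius $\delta$ which lies in one of the discs.

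We also assume the *hyperbolicity condition*

H. $r\varepsilon<1$.

Let $\Omega$ be the set of these configurations. It is translation invariant, and it is compact for convergence on bounded sets. Constants $C,c>0$ depend only on $\varepsilon,\delta,r,L$ and may change from line to line.

Condition G2 is weaker than finite horizon. A periodic configuration satisfies it, for some $\delta$ and $L$, as soon as every horizontal line meets the interior of a disc. This excludes at most finitely many directions of the field.

A solution of (1), with the discs ignored, will be called a *free trajectory*. It is nearly horizontal outside a time interval of bounded length. By G2 there is a $t_{\max}$ such that every free trajectory of duration $t_{\max}$ reaches depth $\delta/2$ in some disc.

Following [17], put $w(q)=e^{\varepsilon q}/\varepsilon$. Since $\theta+\varepsilon y$ is constant along (1), the conformal map $w$ takes free trajectories into straight lines. At a point of $\partial D$ with outer normal $N$, the curve $w(\partial D)$ has radius of curvature

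$$\rho=\frac{e^{\varepsilon x}}{r_D^{-1}+\langle E,N\rangle}.$$

By H, each $w(D)$ is strictly convex. In particular consecutive collisions are with different discs, and flights last between $\delta$ and $t_{\max}$.

Let $s=\arg N+\varepsilon y$ be the direction of the normal to $w(\partial D)$. Let $\varphi\in[-\pi/2,\pi/2]$ be the angle from $N$ to the outgoing velocity. We use the coordinates

$$u=s+\varphi,\qquad v=s-\varphi$$

and the max norm. The collisions with $D$ form the cylinder $M_D=\{|u-v|\le\pi\}/(2\pi,2\pi)\mathbf Z$. Let $M=\bigcup_D M_D$, and let $T$ be the collision map. The involution $I(u,v)=(v,u)$ satisfies $ITI=T^{-1}$. Let $S$ be the closed set of points whose next contact with a disc is tangential. Then $T$ is a local diffeomorphism off $S\cup\partial M$. We write $z_n=T^nz$, and $D_n(z)$ for the disc of $z_n$.

Let $\tau$ be the length of the $w$-image of a flight, and put $a=\frac12\rho\cos\varphi$. Primes refer to the end of the flight. For a flight from $D$, the numbers $\tau,\rho,\rho'$ are comparable to $e^{\varepsilon x_D}$. So we can fix $\lambda>1$ such that $(\lambda-1)\max(a,a')\le\tau/2$ for all free trajectories of duration at most $t_{\max}+1$ from one disc to another.

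**Proposition 2.1** *The map $T$ preserves the measure $\nu=a\,du\,dv$. A vector of slope $\xi=dv/du\in[-1,1]$ is mapped to a vector of slope $\xi'=-1/J$, where*

$$J=\left|\frac{du'}{du}\right|=1+\frac{\tau+a(1+\xi)}{a'}\ \ge\ \max\left(\lambda,\frac{c}{\cos\varphi'}\right). \tag{2}$$

**Proof.** In the $w$-plane the flight is a segment from $P$ to $P'=P+\tau e^{iu}$, and $v'=u+\pi$ modulo $2\pi$. The components of $dP'$ and $dP$ along $ie^{iu}$ give $-\rho'\cos\varphi'\,ds'=\rho\cos\varphi\,ds+\tau\,du$. That is,

$$a'\,du'+(a+a'+\tau)\,du+a\,dv=0,\qquad dv'=du. \tag{3}$$

All the assertions follow from (3). QED

Note that $\nu(M_D)$ is comparable to $e^{\varepsilon x_D}$.

## 3 The main theorems

**Theorem 3.1** *Assume H. There are constants $C,c,\kappa>0$ such that for every $\omega\in\Omega$, every $D\in\omega$ and every $n\ge1$,*

$$\nu\{z\in M_D:\ x_{D_n(z)}-x_D\le\kappa n\}\le Ce^{-cn}\,\nu(M_D). \tag{4}$$

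*Consequently, for Lebesgue almost every initial position and direction,*

$$\liminf_{t\to\infty}\frac{x(t)}{t}\ge\frac{\kappa}{t_{\max}}>0.$$

**Theorem 3.2** *Assume H, and let $\omega\in\Omega$ be periodic with lattice $\Gamma$. Then the collision map on $M/\Gamma$ has finitely many SRB measures $\mu_1,\dots,\mu_N$, and their basins cover almost every point. In the basin of $\mu_i$ we have $q(t)/t\to\mathbf j_i$, where $\langle E,\mathbf j_i\rangle>0$. Each $\mu_i$ is singular with respect to Lebesgue measure.*

**Theorem 3.3** *If $r\varepsilon>1$, there is a periodic configuration of discs of radius $r$, satisfying G1 and G2 for some $\delta$ and $L$, in which a nonempty open set of initial conditions has bounded trajectories.*

**Remark 3.4** Theorem 3.1 applies to every realization of a random configuration with values in $\Omega$. To our knowledge it is new even for weak fields, once periodicity is dropped. The proof gives no explicit value of $\kappa$, and it does not cover $r\varepsilon=1$. The survey [8] suggests that the change of variables $w$ yields ergodicity. We neither use this nor claim that $N=1$.

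Sections 4–6 adapt the theory of dispersing billiards [16], [7]. We include the proofs because the constants must be uniform on $\Omega$. The main new step is Proposition 7.1. It says that orbits spend little time in any finite set of discs in which they start, uniformly in the size and shape of the set. Section 8 converts this into positive speed. The model for that step is the theorem that random walks on nonamenable networks of bounded geometry have positive speed [11].

## 4 Distortion and growth of unstable curves

An *unstable curve* is the graph $W$ of a function $v=g(u)$ such that $|g'|\le1/\lambda$ and $\operatorname{artanh}g'$ has Lipschitz constant at most $C_1$. For $A\subset W$, let $|A|$ be the Lebesgue outer measure of its projection to the $u$-axis. A *stable curve* is the image of an unstable curve under $I$.

Since $J$ is unbounded, we divide $M_D$ into the usual *strips*. The central strip is $\{\pi/2-|\varphi|\ge k_0^{-2}\}$. The others are $\{(k+1)^{-2}\le\pi/2\pm\varphi\le k^{-2}\}$ for $k\ge k_0$. Let $J_n$ denote the product of the factors (2) along $n$ iterates of a vector.

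**Lemma 4.1** *(a) If $C_1$ is large, $T$ maps each unstable curve disjoint from $S\cup\partial M$ onto an unstable curve.*

*(b) Take vectors of slope at most $1/\lambda$ at $z$ and $\bar z$. If $z_j$ and $\bar z_j$ lie in the same strip of the same cylinder for $0\le j\le n$, then*

$$\left|\log\frac{J_n(z)}{J_n(\bar z)}\right|\le C\Big(1+\sum_{j=0}^n\operatorname{dist}(z_j,\bar z_j)^{1/3}\Big).$$

**Proof.** Divide $a,a',\tau$ by $e^{\varepsilon x_D}$. For a given pair of discs they become uniformly Lipschitz functions of $(z,z')$, and $\tau\ge c$.

By (2), $\xi\mapsto\lambda\xi'$ is a Möbius map of $(-1,1)$ into itself. So it does not expand the metric $d\xi/(1-\xi^2)$, and $\xi\mapsto\xi'$ contracts this metric by $1/\lambda$. Hence $\Delta=|\operatorname{artanh}\xi-\operatorname{artanh}\bar\xi|$ satisfies

$$\Delta'\le\Delta/\lambda+C\big(\operatorname{dist}(z,\bar z)+\operatorname{dist}(z',\bar z')\big). \tag{5}$$

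Along an unstable curve $T$ expands distances, so (5) gives (a).

For (b), write $\log J=\log(a'+\tau+a(1+\xi))-\log a'$. The first term is Lipschitz in $(z,z',\xi)$. In one strip we have $|\log\cos\varphi-\log\cos\bar\varphi|\le C|\varphi-\bar\varphi|^{1/3}$. Now sum over $j$, using (5). QED

**Lemma 4.2** *There are $N_0$, $k_0$, $\delta_0>0$ and $\vartheta<1$ with the following properties.*

*(a) In a ball of radius $2\delta_0$, the set $S$ is contained in at most $N_0$ graphs $u=g(v)$ with $|g'|\le1/\lambda$.*

*(b) Let $W$ be an unstable curve with $|W|\le\delta_0$. Cut $W$ at the points of $S$ and at the preimages of the boundaries of the strips. The resulting intervals $W_i$ satisfy $\sum_i\sup_{W_i}J^{-1}\le\vartheta$.*

**Proof.** Suppose the free trajectory of a point is tangent to a disc $D'$ before time $t_{\max}+1$. For nearby points let $P'(u)$ be the corresponding point of $w(\partial D')$ with tangent parallel to $e^{iu}$. Tangency is given by the equation $p=0$, where $p=\langle P'(u)-P,ie^{iu}\rangle$. We have

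$$dp=-(a+\tau)\,du-a\,dv,\qquad \tau=\langle P'-P,e^{iu}\rangle.$$

So in a neighborhood of uniform size, $\{p=0\}$ is a graph as in (a), and $p$ is strictly monotone along unstable curves. Only boundedly many discs are within reach. This proves (a), with $N_0$ independent of $k_0$ and $\delta_0$.

Put $\beta=4k_0^{-2}$, and take $\delta_0$ small compared with $\beta^2$. Suppose some $z\in W$ hits a disc $D'$ with $\cos\varphi'\ge\beta$. Then all free trajectories from $W$ enter $D'$ with $\cos\varphi'\ge\beta/2$. They can meet an earlier disc only with $\cos\varphi'<\beta$, since the trajectory of $z$ misses it. By monotonicity of the functions $p$, the points which meet no earlier disc form an interval. This interval is mapped into the central strip and contributes at most $1/\lambda$ to the sum.

In any case, the rest of $W$ consists of at most $N_0+1$ intervals on which $T$ is smooth and $\cos\varphi'<\beta$. On each of them $\varphi'$ is monotone, so its image crosses each strip at most once. By (2) the sum is at most

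$$\frac1\lambda+C(N_0+1)\Big(\beta+\sum_{k\ge k_0}k^{-2}\Big),$$

which is less than 1 if $k_0$ is large. QED

A *piece* is an unstable curve of length at most $\delta_0$ lying in one strip. It is *long* if its length is at least $\delta_0/2$. The *children* of a piece are the curves $TW_i$ of Lemma 4.2, except that a curve longer than $\delta_0$ is divided into long pieces. Iterating this, we get the *descendants* of $W$ at time $n$. By Lemma 4.1, $J_n$ varies by a bounded factor on the preimage of each descendant. We refer to this as *bounded distortion*.

Let $\mathcal S$ be the union of $S$, $\partial M$ and the boundaries of the strips. Put $d(z)=\min(\delta_0,\operatorname{dist}(z,\mathcal S))$.

**Lemma 4.3** *Let $W$ be a piece, and let $Z_n$ be the sum of $\sup J_n^{-1}$ over its descendants at time $n$. Then $Z_n\le C$. Moreover, for all $n,k\ge0$ and $\eta>0$,*

$$|\{z\in W: d(z_n)<\eta\}|\le C\eta, \tag{6}$$

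$$|\{z\in W:\text{the pieces containing } z_k,\dots,z_{k+n}\text{ are not long}\}|\le C\vartheta^n. \tag{7}$$

**Proof.** Children which were not divided contribute at most $\vartheta Z_n$ to $Z_{n+1}$. The others are long, so by bounded distortion they contribute at most $C|W|$. Hence $Z_n\le C$.

A piece is uniformly transverse to the two boundaries of its strip and to the graphs in Lemma 4.2(a). So it meets $\{d<\eta\}$ in a set of length at most $C\eta$. Multiplying by $Z_n$ gives (6).

In (7) no division occurs after time $k$. Thus the set has length at most $\delta_0\vartheta^nZ_k$. QED

## 5 Stable manifolds and absolute continuity

Put $\ell(z)=\frac14\inf_{n\ge0}\lambda^nd(z_n)$, with $\ell(z)=0$ if the orbit meets $\mathcal S$. Summing (6) over $n$, we get for every piece $W$

$$|\{z\in W:\ell(z)<\eta\}|\le C\eta. \tag{8}$$

**Lemma 5.1** *If $\ell(z)\ge\eta>0$, there is a unique stable curve $W^s_\eta(z)$ centered at $z$, of length $2\eta$, whose points $\bar z$ satisfy $\operatorname{dist}(\bar z_n,z_n)\le\eta\lambda^{-n}$ for all $n\ge0$.*

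**Proof.** The open ball of radius $4\eta\lambda^{-n}$ about $z_n$ misses $\mathcal S$. Take a stable curve of radius $\eta\lambda^{-n}$ centered at $z_n$. By Proposition 2.1, Lemma 4.1 and reversibility, its preimage contains a stable curve of radius $\eta\lambda^{-n+1}$ centered at $z_{n-1}$. Start with a vertical segment at $z_n$ and pull it back to $z$. A subsequential limit as $n\to\infty$ is the required curve.

If there were two such curves, a horizontal segment joining them would stay in the above balls and be expanded forever. This is impossible. QED

Uniqueness also shows that $W^s_\eta(z)$ depends measurably on $z$. Points on $W^s_\eta(z)$ visit the same discs as $z$ at all positive times. The curves $W^u_\eta(z)=IW^s_\eta(Iz)$ are the unstable manifolds.

The use of the Borel-Cantelli Lemma in the next proof, to cope with unbounded derivatives, follows Jakobson and Newhouse [9, Section 10].

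**Proposition 5.2** *Let $W,\bar W$ be unstable curves and $A\subset W\cap\{\ell\ge\eta\}$. Suppose that for each $z\in A$ the curve $W^s_\eta(z)$ meets $\bar W$, at a point $h(z)$. Then $|h(A)|\ge c|A|$, with $c$ independent of $\eta$.*

**Proof.** Prolong $W$ and $\bar W$ slightly, and let $O\supset h(A)$ be open in $\bar W$. By (6) and the Borel-Cantelli Lemma, almost every $z\in A$ satisfies $d(z_j)\ge j^{-2}$ for all large $j$. For such $z$ and all large $n$,

$$4n^{-3}\lambda^{j-n}\le d(z_j)/4\quad\text{for }0\le j\le n.$$

Also $\operatorname{dist}(z_j,T^jh(z))\le\eta\lambda^{-j}\le d(z_j)/4$.

Hence, for $0<b\le4$, there are intervals $I_b(z)\subset W$ and $\bar I_b(z)\subset\bar W$ which $T^n$ maps onto unstable curves of radius $bn^{-3}$ centered at $z_n$ and $T^nh(z)$. Their $j$-th images stay within $d(z_j)/2$ of $z_j$. Lemma 4.1 gives

$$|I_4(z)|\le C|\bar I_{1/4}(z)|.$$

Let $A_N$ be the set of $z$ for which all this holds, and $\bar I_4(z)\subset O$, for every $n\ge N$. The sets $A_N$ increase to almost all of $A$.

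Fix $n\ge N$ with $\eta\lambda^{-n}\le n^{-3}/8$. Choose a maximal family of points of $A_N$ whose intervals $I_1$ are disjoint. Their intervals $I_4$ cover $A_N$. We claim that their intervals $\bar I_{1/4}$ are disjoint.

Indeed, if those of $z$ and $\tilde z$ meet, then

$$\operatorname{dist}(z_j,\tilde z_j)\le2\eta\lambda^{-j}+\tfrac12n^{-3}\lambda^{j-n}<d(z_j),\qquad 0\le j\le n.$$

By induction on $j$, the arc of $W$ from $z$ to $\tilde z$ is mapped by $T^j$ onto an unstable curve which misses $\mathcal S$. At time $n$ this curve is shorter than $n^{-3}$. So $\tilde z\in I_1(z)$, a contradiction.

It follows that $|A_N|\le C|O|$. Let $N\to\infty$ and shrink $O$. QED

**Corollary 5.3** *Let $W$ be a piece and $A\subset W\cap\{\ell\ge\eta\}$. A Borel set which contains $W^s_\eta(z)$ for all $z\in A$ has area at least $c\eta|A|$.*

**Proof.** Prolong $W$. Its vertical translates by at most $c\eta$ meet all these stable curves. Apply Proposition 5.2 and Fubini's theorem. QED

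## 6 Invariant functions

Call a function *s-saturated* if it is constant on each curve $W^s_\eta(z)$, and *u-saturated* if it is constant on each $W^u_\eta(z)$. The next result is a form of Sinai's local ergodic theorem [16]. Lenci [10] used such a form for aperiodic gases without a field. No recurrence is assumed.

**Proposition 6.1** *Let $\omega\in\Omega$, and let $g$ be a measurable function on $M$ with $g\circ T=g$ almost everywhere. Suppose $g$ agrees almost everywhere with a Borel s-saturated function $g^s$ and with a Borel u-saturated function $g^u$. Then $g$ is constant almost everywhere.*

**Proof.** *Step 1.* Choose $b=b(\lambda)$ so that a stable and an unstable curve of radius $b\eta$ intersect whenever their centers are within $2\eta$. Put

$$X_\eta=\{z:\ell(z)\ge b\eta,\ \ell(Iz)\ge b\eta\}.$$

By (8) these sets increase to almost all of $M$ as $\eta\to0$. We claim that $g(z)=g(\bar z)$ for almost every pair $z,\bar z\in X_\eta$ at distance at most $2\eta$.

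Let $G$ be the null set $\{g^s\ne g^u\}$. For almost every $\bar z$, the curve $W^u_{b\eta}(\bar z)$ meets $G$ in a set of length zero. Otherwise the exceptional points would have positive length on some vertical line. Fubini's theorem and Proposition 5.2, with time reversed, would then show that $G$ has positive length on a positive measure set of vertical lines.

Fix such a $\bar z$. Apply Proposition 5.2 to horizontal segments and $W^u_{b\eta}(\bar z)$. For almost every $z$, the intersection point of $W^s_{b\eta}(z)$ and $W^u_{b\eta}(\bar z)$ is not in $G$. So $g^s(z)=g^u(\bar z)$, which proves the claim.

*Step 2.* By (6) there is an $N_1$ such that, for every piece $W$ and every $\eta>0$,

$$\sum_{n>N_1}|\{z\in W:d(z_n)<4b\eta\lambda^{-n}\}|\le\eta/4.$$

Suppose the points $T^nz$ and $T^nIz$, $0\le n\le N_1$, avoid $\mathcal S$. Then the same holds uniformly in a square $Q$ about $z$. For small $\eta$, the set $\{\ell<b\eta\}$ occupies at most a quarter of each horizontal segment of length $\eta$ in $Q$. The same is true of $\{\ell\circ I<b\eta\}$ and vertical segments.

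So every square of side $\eta$ in $Q$ meets $X_\eta$ in positive measure. By Step 1, $g$ is almost everywhere constant on $Q\cap X_\eta$. Letting $\eta\to0$, we see that it is almost everywhere constant on $Q$.

*Step 3.* Let $Y$ be the set of interior points of $M$ near which $g$ is almost everywhere constant. If $T$ is a local diffeomorphism at $z$, then $z\in Y$ if and only if $Tz\in Y$.

Suppose no $z_n$ with $n\ge1$ lies on $\partial M$ or on the boundary of a strip. Then Step 2 applies to $z_{N_1+1}$, and so $z\in Y$. The points for which this supposition fails lie on countably many graphs $u=g_i(v)$ of slope at most $1/\lambda$, by Proposition 2.1 and Lemma 4.2(a). Reversing time, we find that the interior points outside $Y$ also lie on countably many graphs $v=g_i(u)$ of slope at most $1/\lambda$.

Hence these points form a countable set, which cannot disconnect a cylinder. Thus $g$ has a constant value $g_D$ almost everywhere on $M_D$.

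*Step 4.* Suppose two discs are joined by a flight, possibly a tangential one. By convexity in the $w$-plane they are joined by an open set of transverse flights. So they have the same value $g_D$.

To a point $q$ outside the discs and a direction $\theta$, assign the value of the first disc touched by the trajectory. A nearby trajectory ends on one of the discs which the given free trajectory touches up to its first transverse crossing. Consecutive discs in this list are joined by flights. So the assigned value is locally constant in $(q,\theta)$. The complement of the discs is connected, and therefore all $g_D$ are equal. QED

## 7 Escape from finite sets of discs

Let $Uf=f\circ T$, a unitary operator on $L^2(\nu)$, and put $A_n=\frac1n\sum_{k=1}^nU^k$. We identify a set $\mathcal K$ of discs with the union of the corresponding cylinders.

**Proposition 7.1** *For each $\eta>0$ there is an $n$ such that, for every $\omega\in\Omega$ and every finite $\mathcal K\subset\omega$,*

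$$\langle A_n1_{\mathcal K},1_{\mathcal K}\rangle\le\eta\,\nu(\mathcal K).$$

**Proof.** Suppose not. Then for each $j$ there are $\omega_j$ and $\mathcal K_j$ such that $\chi_j=1_{\mathcal K_j}$ satisfies $\langle A_j\chi_j,\chi_j\rangle>\eta\,\nu(\mathcal K_j)$.

Let $\sigma_j$ be the spectral measure of $\chi_j$, normalized to have mass 1. Passing to a subsequence, we may assume that $\sigma_j\to\sigma$ weakly. The functions $e_n(\zeta)=\frac1n\sum_{k=1}^n\zeta^k$ on the unit circle are bounded by 1, and they tend to 0 uniformly away from $\zeta=1$. Hence

$$\sigma(\{1\})\ge\eta. \tag{9}$$

We now take a local limit in the sense of Benjamini and Schramm [1]. Mark the discs of $\mathcal K_j$. Choose $D\in\mathcal K_j$ with probability $\nu(M_D)/\nu(\mathcal K_j)$, and translate the marked configuration by $-q_D$. This gives a probability measure $\mathbf P_j$ on the compact space of marked configurations which have a disc centered at 0. We call this disc the *root*. We may assume that $\mathbf P_j\to\mathbf P$ weakly. For any marked configuration, let $\chi$ be the indicator of the marked cylinders.

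Fix a continuous function $0\le\psi\le1$ on the plane, with compact support, which equals 1 on the ball of radius $L+r$ about 0. Let $F\ge0$ be a function of finitely many of the values $\chi(z_k)$, $k\in\mathbf Z$. For a point $h$ of the plane put

$$\Phi_h(F)=\sum_D\psi(q_D-h)\int_{M_D}F\,d\nu.$$

This is a continuous function of the marked configuration, because almost every finite orbit segment has no tangencies and so persists under perturbation.

Translation by $-q_D$ multiplies $\nu$ by $e^{-\varepsilon x_D}$, which is comparable to $1/\nu(M_D)$. By G1, the sum $\sum_{D\in\mathcal K_j}\psi(q-q_D-h)$ is bounded uniformly in $q$ and $h$. Therefore

$$\int\Phi_h(F)\,d\mathbf P_j\le\frac{C}{\nu(\mathcal K_j)}\int F\,d\nu, \tag{10}$$

where the last integral is taken in $(\omega_j,\mathcal K_j)$. *The constant does not depend on $h$ or $F$.*

Apply (10) to $F=|A_n\chi-A_m\chi|^2$ and to $F=|A_n\chi-A_n^*\chi|^2$, and let $j\to\infty$. The right sides tend to

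$$C\int|e_n-e_m|^2\,d\sigma\qquad\text{and}\qquad C\int|e_n-\bar e_n|^2\,d\sigma.$$

Both tend to 0 as $n,m\to\infty$. Countably many values of $h$ suffice to cover the plane. So there is a sequence $n_i\to\infty$ such that, for $\mathbf P$-almost every marked configuration, $A_{n_i}\chi$ and $A_{n_i}^*\chi$ converge $\nu$-almost everywhere to the same function $g$.

The function $\limsup A_{n_i}\chi$ is invariant and s-saturated. The function $\limsup A^*_{n_i}\chi$ is u-saturated. By Proposition 6.1, $g$ is a constant $\bar g\in[0,1]$, which depends only on the marked configuration.

The $\mathbf P_j$-expectation of the mean of $A_n\chi$ over the root cylinder is $\int e_n\,d\sigma_j$. Let $j\to\infty$, and then let $n=n_i\to\infty$. By (9),

$$\int\bar g\,d\mathbf P=\sigma(\{1\})\ge\eta.$$

On the other hand $\int A_n\chi_j\,d\nu=\nu(\mathcal K_j)$. So (10) with $F=A_n\chi$ gives, in the same limit,

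$$\int\bar g\,\Phi_h(1)\,d\mathbf P\le C.$$

Take $h=(x,0)$. By G2 some disc has its center within $L+r$ of $h$, and so $\Phi_h(1)\ge ce^{\varepsilon x}$. We obtain $c\eta e^{\varepsilon x}\le C$ for every $x$, a contradiction. QED

Regard functions of discs as functions on $M$ which are constant on cylinders, with the norms $\|\cdot\|_p$ of $L^p(\nu)$. For such a function let $K_nf(D)$ be the $\nu$-mean of $A_nf$ over $M_D$.

**Corollary 7.2** *With $n$ as in Proposition 7.1, $\|K_n\|_{2\to2}\le12\sqrt\eta$ for all $\omega\in\Omega$.*

**Proof.** For $\alpha,\beta\ge0$ we have

$$\alpha\beta\le\sqrt\eta\,(\alpha^2+\beta^2)+\eta^{-1/2}\min(\alpha,\beta)^2.$$

Let $f\ge0$ have finite support. Use this inequality with $\alpha=f$ and $\beta=U^kf$, and write $\min(\alpha,\beta)^2=\int_0^\infty1_{\alpha^2>t}1_{\beta^2>t}\,dt$. Proposition 7.1, applied to the sets $\{f^2>t\}$, gives $\langle A_nf,f\rangle\le3\sqrt\eta\,\|f\|_2^2$.

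For nonnegative unit vectors $f,g$ it follows that

$$\langle K_nf,g\rangle\le\langle A_n(f+g),f+g\rangle\le12\sqrt\eta.$$

Since $K_n$ is a positive operator, this bounds its norm. QED

## 8 Proof of positive drift

The successive discs do not form a Markov chain, so we cannot simply iterate $K_n$. The next lemma lets us compare the motion of an unstable curve with that of the whole cylinder. Its constant is independent of the time.

**Lemma 8.1** *For every piece $W\subset M_D$, every $n\ge1$ and every function $f\ge0$ of discs,*

$$\frac1n\sum_{k=1}^n\int_Wf(D_k(z))\,du\le C\big(K_n(f^4)(D)\big)^{1/4}.$$

**Proof.** Let $W_i=W\cap\{e^{-i-1}<\ell\le e^{-i}\}$ for $i\ge0$. By (8), $|W_i|\le Ce^{-i}$. The stable manifolds of radius $e^{-i-1}$ through $W_i$ lie in $\{\cos\varphi\ge ce^{-i}\}$, and $D_k$ is constant on each of them. So Corollary 5.3 gives, for every disc $D'$,

$$|W_i\cap\{D_k=D'\}|\le Ce^{2i}\,\frac{\nu(M_D\cap\{D_k=D'\})}{\nu(M_D)}.$$

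By Hölder's inequality, the part of the left side of the lemma which comes from $W_i$ is at most

$$C\,e^{-3i/4}\big(e^{2i}K_n(f^4)(D)\big)^{1/4}.$$

Sum over $i$. QED

Let $W\subset M_D$ be a long piece, with normalized length as probability measure. Fix $n$, to be chosen below. Let $k_1,k_2,\dots$ be independent of $z$ and of each other, and uniformly distributed on $\{1,\dots,n\}$. Put $t_0=0$. Let $t_j$ be the first time $t\ge t_{j-1}+k_j$ at which $z_t$ lies in a long descendant of $W$.

Given the history up to time $t_{j-1}$, the point $z_{t_{j-1}}$ has density at most $C$ on its piece, by bounded distortion. So (7) shows that $R_j=t_j-t_{j-1}-k_j$ satisfies

$$\Pr(R_j>t\mid\text{history},\,k_j)\le C\vartheta^t, \tag{11}$$

with $C$ independent of $n$.

**Lemma 8.2** *There are $n$ and $p$ such that, for every set $\mathcal K$ of discs and every $j$,*

$$\Pr(D_{t_j}\in\mathcal K)\le2^{-j}\left(\frac{\nu(\mathcal K)}{\nu(M_D)}\right)^{1/p}.$$

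**Proof.** Let $\Lambda$ bound the distance between the centers of consecutive discs. Choose $\gamma>0$ with $e^{2\gamma\Lambda}\vartheta<1$. Then choose $m\ge2$ with $8m\gamma>\varepsilon$, and put $p=8m$. For $f\ge0$ define

$$f^*(D)=\sup_{D'}e^{-\gamma|q_D-q_{D'}|}f(D').$$

Since $p\gamma>\varepsilon$, we have $\sum_D\nu(M_D)e^{-p\gamma|q_D-q_{D'}|}\le C\nu(M_{D'})$. Hence $\|f^*\|_p\le C\|f\|_p$.

Now $f(D_{t_j})\le e^{\gamma\Lambda R_j}f^*(D_{t_{j-1}+k_j})$. Condition on the history up to time $t_{j-1}$. The Cauchy-Schwarz inequality and (11), followed by Jensen's inequality and Lemma 8.1, give

$$\mathbf E\big[f(D_{t_j})\mid\text{history}\big]\le\Psi f(D_{t_{j-1}}),\qquad \Psi f=C_2\Big(K_n\big((f^*)^{4m}\big)\Big)^{1/4m}.$$

Here $C_2$ does not depend on $n$. Moreover,

$$\|\Psi f\|_p\le C_2\,\|K_n\|_{2\to2}^{1/4m}\,\|f^*\|_p.$$

By Corollary 7.2 we can fix $n$ so that $\|\Psi f\|_p\le\frac12\|f\|_p$ for all $f$ and all $\omega\in\Omega$. Conditioning $j$ times, we get $\Pr(D_{t_j}\in\mathcal K)\le\Psi^j1_{\mathcal K}(D)$. Finally,

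$$\Psi^j1_{\mathcal K}(D)\,\nu(M_D)^{1/p}\le\|\Psi^j1_{\mathcal K}\|_p\le2^{-j}\nu(\mathcal K)^{1/p}.\qquad\text{QED}$$

**Proof of Theorem 3.1.** Write $X_t=x_{D_t}-x_D$ for integer $t$. We first treat a long piece $W$.

By (11) the increments $t_j-t_{j-1}$ have uniformly bounded conditional exponential moments. So there is a $B$ such that $t_{\lceil t/B\rceil}\le t$, except with probability $Ce^{-ct}$. For any fixed $\kappa_1>0$, the first $t+1$ increments are at most $\kappa_1t$, again except with exponentially small probability.

Outside these events there is a $j\in[t/B,t]$ with $t-\kappa_1t\le t_j\le t$. If also $X_t\le\kappa_1t$, then $D_{t_j}$ belongs to

$$\mathcal K=\{D':\ x_{D'}-x_D\le(1+\Lambda)\kappa_1t,\ \ |y_{D'}-y_D|\le\Lambda t\}.$$

We have $\nu(\mathcal K)\le Ct\,e^{\varepsilon(1+\Lambda)\kappa_1t}\nu(M_D)$. By Lemma 8.2, the probability that $D_{t_j}\in\mathcal K$ for some $j\ge t/B$ is at most

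$$C\,2^{-t/B}\big(t\,e^{\varepsilon(1+\Lambda)\kappa_1t}\big)^{1/p}.$$

This is exponentially small if $\kappa_1$ is small. Thus $\Pr(X_t\le\kappa_1t)\le Ce^{-ct}$.

Next let $W$ be any piece, and put $\kappa=\kappa_1/2$ and $\kappa_2=\kappa/(2\kappa_1+2\Lambda)$. By (7), outside a set of length $C\vartheta^{\kappa_2t}$, the orbit enters a long descendant at some first time $t'\le\kappa_2t$. We have $\kappa_1(t-t')-\Lambda t'\ge\kappa t$. Apply the previous estimate to these descendants, with bounded distortion. This gives

$$|\{z\in W:X_t\le\kappa t\}|\le Ce^{-ct}.$$

Each horizontal line in $M_D$ can be cut into pieces, with a bounded number in each strip. On the $k$-th strip the density of $\nu/\nu(M_D)$ is at most $Ck^{-2}$. Summing over the strips and integrating over the lines proves (4).

The last assertion of the theorem follows from (4), the Borel-Cantelli Lemma, and the bound $t_{\max}$ on flight times. QED

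## 9 Construction of the SRB measures

We prove Theorem 3.2 by averaging the iterates of an unstable curve, as in [13]. We work on $M/\Gamma$, which is a finite union of cylinders.

Choose a dense sequence of continuous functions on $M/\Gamma$. Let $\Theta(z)$ be the sequence of upper and lower limits of their Birkhoff averages along the orbit of $z$. The Borel map $\Theta$ is invariant and s-saturated.

**Claim 1.** *Almost every point lies in one of finitely many level sets $B_1,\dots,B_N$ of $\Theta$, each of positive area.*

Let $B$ be the preimage under $\Theta$ of a Borel set, and suppose $B$ has positive area. There are horizontal pieces in which $B$ has relative length arbitrarily close to 1. Stop each point at its first long descendant, which exists almost everywhere by (7). Bounded distortion gives *long* pieces in which $B$ has relative length arbitrarily close to 1.

By (8) and Corollary 5.3, $B$ has area at least $c$. So the image of area under $\Theta$ gives every Borel set measure either 0 or at least $c$. This proves Claim 1.

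**Claim 2.** *Suppose pieces $W_j$ converge uniformly to a curve $W$, and $|W_j\setminus B_i|\to0$. Then $|W\setminus B_i|=0$.*

Otherwise there is a set $A\subset W\setminus B_i$ of positive length, away from the endpoints, on which $\ell\ge\eta>0$. For large $j$ its stable manifolds meet $W_j$, at points outside $B_i$. Proposition 5.2 gives $|W_j\setminus B_i|\ge c|A|$, a contradiction.

By the proof of Claim 1, Claim 2 and the Arzelà-Ascoli theorem, there is a long piece $W$ with $|W\setminus B_i|=0$. All its descendants have the same property. Let $m_W$ denote length on $W$, and let $\mu_i$ be a weak limit point of

$$\frac{1}{n|W|}\sum_{k=0}^{n-1}T^k_*m_W.$$

By (6), $\mu_i(\mathcal S)=0$. Since $T$ is continuous off $\mathcal S$, the measure $\mu_i$ is invariant.

We have $T^k_*m_W\le\sum_V(\sup J_k^{-1})\,m_V$, where $V$ runs over the descendants at time $k$. The coefficients have bounded sum, by Lemma 4.3. The pieces have compact closure in the space of curves, if we allow single points as limits. Hence $\mu_i\le\int m_V\,d\pi(V)$ for a finite measure $\pi$ carried by limits of descendants of $W$. Claim 2 gives $\mu_i(B_i)=1$.

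The map $\Theta$ is constant on $B_i$. So Birkhoff's theorem shows that $\mu_i$ is ergodic and that its basin contains $B_i$. The basins of these measures cover almost every point, and therefore there are no other SRB measures.

The displacement and the duration of a flight are bounded functions, continuous off $\mathcal S$. Thus $q(t)/t$ converges in the basin of $\mu_i$ to the quotient $\mathbf j_i$ of their $\mu_i$-integrals. Theorem 3.1 gives

$$\langle E,\mathbf j_i\rangle\ge\varepsilon\kappa/t_{\max}>0.$$

Finally, $\mu_i$-almost every point has $x(t)\to-\infty$ as $t\to-\infty$, by Birkhoff's theorem for $T^{-1}$. By Theorem 3.1 and reversibility, Lebesgue almost every point has $x(t)\to+\infty$ as $t\to-\infty$. So $\mu_i$ is singular. This completes the proof of Theorem 3.2.

## 10 Fields above the threshold

Elliptic periodic orbits for $r\varepsilon>1$ were found in [17]. For Theorem 3.3 we need a stable one with zero displacement. We use the following theorem of Rüssmann [15]: *an elliptic fixed point of a real analytic area preserving map of the plane is Lyapunov stable if its rotation number is Diophantine.*

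**Proof of Theorem 3.3.** Define $\beta_0\in(0,\pi/2)$ by $r\varepsilon\sin\beta_0=1$, and take $\beta$ slightly larger than $\beta_0$. Consider the free trajectory with $\theta+\varepsilon y=\pi/2$, between $y=-\beta/\varepsilon$ and $y=\beta/\varepsilon$. This arc is symmetric about the $x$-axis. Place a disc of radius $r$ at each end, so that the arc leaves one disc and meets the other along the normal.

The top of the lower disc has height $-\beta/\varepsilon+r(1-\cos\beta)$. This is negative, because $r\varepsilon(1-\cos\beta_0)=\tan(\beta_0/2)<\beta_0$. So the discs are disjoint. Each half of the arc stays beyond the tangent line at its endpoint. Hence the arc is an orbit of period two.

At both endpoints $\langle E,N\rangle=-\varepsilon\sin\beta$. Also $\tau=2e^{\varepsilon x}\sin\beta/\varepsilon$, where $x$ is their common abscissa. So

$$\frac\tau\rho=2\sin\beta\Big(\frac1{r\varepsilon}-\sin\beta\Big).$$

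This is negative and tends to 0 as $\beta\downarrow\beta_0$. The derivation of (3) remains valid for $\rho<0$, and here $a=a'=\rho/2$. Thus $DT^2$ has eigenvalues $e^{\pm2i\alpha}$, where $\cos\alpha=1+\tau/\rho$.

Choose $\beta$ so that $\alpha/\pi$ is Diophantine. Near the orbit, $T^2$ is analytic and preserves $|a|\,du\,dv$. By Rüssmann's theorem all sufficiently close trajectories stay close, and hence are bounded.

Now repeat the pair of discs along a sparse lattice which has no nonzero horizontal vector. Horizontal lines are dense in the quotient torus, so G1 and G2 hold for suitable $\delta$ and $L$. The bounded trajectories are unaffected. QED
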